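# Deleting to bounded rank-width: constant-factor approximation, single-exponential time, and polynomial kernels

Claude

*Autonomous unpublished manuscript*

## Abstract

Let 𝓗 be a hereditary, CMSO₁-definable graph class of bounded rank-width. We prove that vertex deletion to 𝓗 has a deterministic constant-factor approximation, even with weights. It also has a deterministic $2^{O(k)}n^{O(1)}$ algorithm and a polynomial kernel. In particular, all three hold for deletion to rank-width at most $w$, for every fixed $w$. The approximation is new already for distance-hereditary graphs.

## 1. Introduction

A *solution* to **𝓗-Deletion** in a graph $G$ is a set $S\subseteq V(G)$ with $G-S\in\mathcal H$.

Fomin, Lokshtanov, Misra and Saurabh [FLMS] studied minor-closed classes 𝓗 of bounded treewidth. Their key idea is that, once all protrusions are reduced, a vertex sampled proportionally to its degree lies in any given solution with constant probability. We carry this idea over to dense classes, where treewidth is replaced by rank-width.

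### Previous results

The best results we know for deletion to rank-width at most $w$ are as follows. The case $w=1$ is deletion to distance-hereditary graphs.

- **Approximation.** Agrawal et al. [ALMSZ] gave ratio $O(\log^3 n)$ for $w=1$ and asked whether a polylogarithmic ratio is possible for general $w$. Ahn, Kim and Lee [AKL] gave a constant ratio for the subclass of ptolemaic graphs, and recorded a constant ratio for $w=1$ as open.
- **Parameterized algorithms.** Kanté et al. [KKKP] observed fixed-parameter tractability for every $w$. Eiben, Ganian and Kwon [EGK] gave time $37^kn^{O(1)}$ for $w=1$. They noted that for general $w$ even time $2^{2^{O(k)}}n^{O(1)}$ was open.
- **Kernels.** Kim and Kwon [KK] gave a polynomial kernel for $w=1$. We know of none for $w\ge2$.

For minor-closed classes of bounded treewidth, the unweighted results are in [FLMS, KLP+]. Włodarczyk [W] obtained a randomized constant-factor approximation with weights.

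### New results

CMSO₁ is monadic second-order logic on graphs, with quantification over vertices and vertex sets and with modular counting.

**Theorem 1.** Let 𝓗 be a nonempty, hereditary, CMSO₁-definable class of graphs of rank-width at most $w$. On arbitrary input graphs, 𝓗-Deletion has the following deterministic algorithms.

1. For nonnegative rational vertex weights, a polynomial-time approximation whose ratio depends only on $w$.
2. A $2^{O(k)}n^{O(1)}$-time algorithm that finds a minimum-weight solution among those with at most $k$ vertices, if there is one.
3. For the unweighted problem, a polynomial kernel parameterized by the solution size $k$.

The theorem covers:

- the graphs of rank-width at most $w$, which are CMSO₁-definable [O, CO];
- the graphs excluding a finite set of vertex-minors that includes a circle graph [CO, GKMW];
- the graphs excluding a finite set of minors that includes a planar graph.

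The first case answers the questions above. The last derandomizes the approximation of [W].

For infinite 𝓗 the problem is APX-hard [LuY], and it has no $2^{o(k)}n^{O(1)}$ algorithm under the Exponential Time Hypothesis [Ko]. Parts 1 and 2 are therefore optimal in form. Our constants and polynomial degrees depend on 𝓗 and are large. For $w=1$, parts 2 and 3 do not improve the specialized bounds of [EGK, KK].

### Method

Degrees are uninformative in dense graphs, and our main step is to find a substitute. We assign to each vertex $v$ a bounded set $T(v)$, so that the cut-rank of *every* small set $X$ is witnessed inside $\bigcup_{v\in X}T(v)$. These sets play the role that edges play in [FLMS]. When we cannot construct them, we find a family of bounded sets of which every solution meets at least half.

As in [W], we then sample protrusions instead of replacing them by gadgets. The kernel uses a dense version of the near-protrusions of [FLMS].

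## 2. Preliminaries

Fix 𝓗 and $w\ge1$. All linear algebra is over $\mathbb F_2$. Let $M$ be the adjacency matrix of $G$, and let $V=V(G)$. For a set-valued map $T$, write $T(X)=\bigcup_{x\in X}T(x)$. The *trace* of a vertex $v$ on a set $Z$ is $N(v)\cap Z$.

The *cut-rank* of $X\subseteq V$ is $\rho_G(X)=\operatorname{rank}M[X,V\setminus X]$. The vertices of $X$ have at most $2^{\rho(X)}$ traces on $V\setminus X$. The function $\rho$ is symmetric and submodular [OS]. Hence
$$\rho(A\setminus B)+\rho(B\setminus A)\le\rho(A)+\rho(B).\tag{1}$$

A *rank-decomposition* is a tree with leaf set $V$ whose internal nodes have degree three. Each edge splits $V$ into two *sides*. The width is the largest cut-rank of a side, and the rank-width $\operatorname{rw}(G)$ is the least width. Graphs with at most one vertex have rank-width 0.

Rank-width does not increase in induced subgraphs. For fixed $w$, one can in polynomial time find a decomposition of width at most $w$ or report that there is none [HO].

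Call $S$ a *modulator* if $\operatorname{rw}(G-S)\le w$. Every solution is a modulator. Call $P$ a *protrusion* if $\rho_G(P)\le2w$ and $\operatorname{rw}(G[P])\le w$.

### Types

Choose $h\ge1$ bounding the quantifier rank and the moduli of a sentence defining 𝓗. In a *labelled graph*, each vertex has one label; we allow the graph with no vertices. Its *type* is its equivalence class under CMSO₁ sentences with quantifier rank and moduli at most $h$. The type determines which labels occur.

We use the following standard facts [CE, CMR].

**(T1)** Over a set of $L$ labels there is a finite number $N_L$ of types. The type after relabelling by a given function depends only on the previous type. If two disjoint labelled graphs are joined by a given rule on pairs of labels, the resulting type depends only on their types.

**(T2)** Let $P\subseteq V$ be labelled so that equally labelled vertices have the same neighbours outside $P$. Replace $G[P]$ by a labelled graph of the same type, attached to the outside according to labels. Then membership in 𝓗 is unchanged.

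**(T3)** Fix $L$. Given a weighted graph of rank-width at most $w$ with at most $L$ labels, a type $\tau$ and an integer $i$, one can in polynomial time find a minimum-weight set of exactly $i$ vertices whose deletion leaves type $\tau$, or report that there is none.

Facts (T1) and (T2) are instances of the Feferman–Vaught theorem. Fact (T3) is the usual tree-automaton dynamic program, with tables indexed by state and cardinality. In particular, membership in 𝓗 is decidable in polynomial time.

## 3. Partitions into sets of small cut-rank

A set $P$ is *titanic* if it is not the union of three subsets, each of cut-rank less than $\rho(P)$. Singletons and sets of cut-rank zero are titanic. This notion and the uncrossing arguments below come from [RS, HO].

**Lemma 2.** A set of cut-rank at most $2w$ can be partitioned in polynomial time into at most $9^w$ titanic sets, each of cut-rank at most $2w$.

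*Proof.* Suppose $P$ is the union of three subsets of smaller cut-rank. For any two of them, $A$ and $B$, inequality (1) lets us replace $A$ by $A\setminus B$, or $B$ by $B\setminus A$, without increasing cut-rank. So we can make the three subsets disjoint and recurse on them. The recursion has depth at most $2w$.

It remains to find the subsets when they exist. For $A\subseteq P$, put
$$g(A)=\min\{\rho(A'):A\subseteq A'\subseteq P\}.$$
This function is monotone and submodular, and it can be evaluated by submodular minimization.

Let $\operatorname{cl}(I)=\{a\in P:g(I\cup\{a\})=g(I)\}$. Submodularity gives $g(\operatorname{cl}(I))=g(I)$. Every element of a set attaining $g(\operatorname{cl}(I))$ then lies in $\operatorname{cl}(I)$, so $\rho(\operatorname{cl}(I))=g(I)$.

Given $A\subseteq P$ with $\rho(A)<\rho(P)$, greedily pick elements of $A$ that increase $g$. This yields $I\subseteq A$ with $A\subseteq\operatorname{cl}(I)$ and $|I|\le g(I)\le\rho(A)<2w$. It therefore suffices to test all triples of sets $\operatorname{cl}(I)$ with $|I|<2w$. ∎

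**Lemma 3.** Let $\operatorname{rw}(H)\le w$. Let $V(H)$ be partitioned into titanic *atoms* of cut-rank at most $2w$, of which $m$ are marked. For every integer $t\ge1$, the set $V(H)$ can be partitioned into at most $\max(1,4m/t)$ *pieces* such that each piece

- is a union of atoms,
- contains at most $t$ marked atoms, and
- has cut-rank at most $2w$.

If all atoms are singletons, the pieces can be found in polynomial time.

*Proof.* If $m\le t$, take one piece. Otherwise, fix a rank-decomposition of width at most $w$.

*Step 1: a tree on the atoms.* Say that $Z$ *attracts* an atom $P$ if $\rho(Z')\ge\rho(P)$ whenever $Z\cap P\subseteq Z'\subseteq P$. This property passes to supersets of $Z$. Since $P$ is titanic, one of any three sets covering $V(H)$ attracts it. By submodularity,
$$Z\text{ attracts }P\quad\Longrightarrow\quad\rho(Z\cup P)\le\rho(Z).\tag{2}$$

If both sides of some tree edge attract $P$, assign $P$ to such an edge. Otherwise, orient each edge towards its attracting side. A sink cannot be internal, because its three outward sides cover $V(H)$. Thus some leaf $x$ has $\{x\}$ attracting $P$, and we assign $P$ to $x$. Here $x\in P$, since otherwise every set would attract $P$. So each leaf receives at most one atom.

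For each atom assigned to an edge, subdivide that edge and attach a new leaf carrying the atom. Consider a segment of an original edge with sides $Z$ and $\overline Z$. Every atom now placed on the $Z$ side is attracted by $Z$, and likewise for $\overline Z$.

Move the atoms, one at a time, entirely to their sides. A move does not change how the cut meets any other atom. By (2) and symmetry, it does not increase the cut-rank. Hence the union of the atoms on one side of the segment has cut-rank at most $w$.

Root the tree inside one segment, discard branches without atoms, and suppress nodes with one child. We obtain a rooted binary tree whose leaves are the atoms. Let $V_u$ be the union of the atoms below a node $u$. Then $\rho(V_u)\le w$ for internal nodes and $\rho(V_u)\le 2w$ for leaves. For singleton atoms, simply rooting the decomposition gives such a tree.

*Step 2: cutting the tree.* Call a node *heavy* if more than $t$ marked atoms lie below it, and *light* otherwise. The root is heavy and the leaves are light. Let $\ell$ be the number of heavy nodes with no heavy child. Their children give $2\ell$ pieces.

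There are $\ell-1$ nodes with two heavy children. So the nodes with exactly one heavy child form at most $2\ell-1$ maximal vertical paths. Along each path, group consecutive light children greedily, with at most $t$ marked atoms per group.

Each group gives a piece $V_u\setminus V_v$ with $u,v$ heavy, which has cut-rank at most $2w$ by (1). Two consecutive groups together contain more than $t$ marked atoms.

If all groups together contain $m'$ marked atoms, the number of pieces is thus at most $4\ell+2m'/t$. This is at most $4m/t$, because $\ell t+m'\le m$. ∎

Put $\lambda=8\cdot4^w$. We need the following well-known linear bound.

**Corollary 4.** If $\operatorname{rw}(H)\le w$ and $\emptyset\ne Z\subseteq V(H)$, then the vertices of $H$ have at most $\lambda|Z|$ traces on $Z$.

*Proof.* Apply Lemma 3 to singleton atoms, with $Z$ marked and $t=1$. Each piece contributes at most $2\cdot4^w$ traces. ∎

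## 4. Local certificates for rank

A *pivot* of a matrix with ordered columns is the index of a column outside the span of the earlier columns. The pivot columns span the column space.

**Lemma 5.** Fix $c,d\ge1$. Let $D$ be a binary matrix with columns $1,\dots,n$. Suppose that, for every $i$, the rows with a 1 in column $i$ have at most $d$ distinct restrictions to $[i,n]$.

Then one can compute in polynomial time, for each row $y$, a set $\Pi(y)$ of at most $(cd+1)^c$ indices with this property: for every set $Y$ of at most $c$ rows, all pivots of $D[Y,[1,n]]$ lie in $\Pi(Y)$.

*Proof.* Let $\Sigma_i$ be the set of those at most $d$ restrictions. A *state* is a matrix with at most $c$ rows whose columns are indexed by an interval $[b,n]$.

From a state with fewer than $c$ rows we may make the following move. Choose a pivot $i$ of the state, discard the columns before $i$, and append a member of $\Sigma_i$ as a new row. There are at most $cd$ choices.

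Let $\Pi(y)$ consist of all pivots of all states reachable from the one-row state $y$. There are at most $(cd+1)^{c-1}$ such states, each with at most $c$ pivots. This proves the size bound.

Suppose that some pivot $j$ of $D[Y,[1,n]]$ lies outside $\Pi(Y)$. Let $u_i\in\mathbb F_2^Y$ be the $i$-th column of this submatrix, and put
$$U_b=\operatorname{span}\{u_i:b\le i<j\}.$$

For each $y\in Y$, choose a state of the form $D[Z_y,[b_y,n]]$ that is reachable from $y$, where $y\in Z_y\subseteq Y$ and $b_y\le j$. The initial state has this form. Choose one with $|Z_y|$ maximum. Let $\pi_y$ be the projection of $\mathbb F_2^Y$ that sets the coordinates outside $Z_y$ to zero.

If $i<j$ is a pivot of this state, then $u_i$ is supported in $Z_y$. Otherwise some row of $Y\setminus Z_y$ has a 1 in column $i$, and a move appends its restriction, contradicting maximality. So $\pi_yu_i=u_i$ for these pivots.

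The index $j$ is not a pivot of the state. Thus, for every $i\in[b_y,j]$, the vector $\pi_yu_i$ is a combination of the vectors $\pi_yu_{i'}=u_{i'}$ for pivots $i'\in[b_y,j)$. Consequently
$$\pi_y\bigl(u_j+U_{b_y}\bigr)\subseteq U_{b_y}.\tag{3}$$

Starting with $u_j$, apply the maps $\mathrm{id}-\pi_y$ for all $y\in Y$, in nonincreasing order of $b_y$. The spaces $U_{b_y}$ increase along this order. By (3) and induction, after processing $y$ the vector lies in $u_j+U_{b_y}$.

The final vector is zero, because the sets $Z_y$ cover $Y$. Hence $u_j\in U_1$, contradicting that $j$ is a pivot. ∎

A *$d$-elimination* of a binary matrix is an ordering $x_1,\dots,x_n$ of its columns, together with indices $p(i)>i$ for $i<n$, satisfying the following condition. The rows on which $x_i$ and $x_{p(i)}$ differ have at most $d$ distinct restrictions to $\{x_i,\dots,x_n\}$.

This is a form of near-twin elimination. See [KS] for another use of near-twins in graphs of small rank-width.

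**Lemma 6.** Fix $c,d\ge 1$. Let $E$ be a matrix with column set $C$, given with a $d$-elimination. In polynomial time one can compute sets $T(y)\subseteq C$ for rows $y$, and $T^\circ(x)\subseteq C$ for columns $x$, all of size $O_{c,d}(1)$, such that the following holds.

For every row set $Y$ and column set $Z$ with $|Y|+|Z|\le c$, the columns in $(T(Y)\cup T^\circ(Z))\setminus Z$ span the column space of $E[Y,C\setminus Z]$.

*Proof.* Append a unit row $e_x$ for every column $x$. The new matrix $E^+$ has a $(d+2)$-elimination.

Form $D$ by taking its $i$-th column to be the sum of columns $x_i$ and $x_{p(i)}$ of $E^+$, and its last column to be $x_n$. This transformation is invertible, and $D$ satisfies the hypothesis of Lemma 5 with parameter $d+2$.

For each row $y$ of $E^+$, let $T(y)$ consist of $x_i$ and, when defined, $x_{p(i)}$, for all $i\in\Pi(y)$. Put $T^\circ(x)=T(e_x)$.

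Let $Y^+=Y\cup\{e_x:x\in Z\}$. By Lemma 5, the columns $T(Y^+)$ span $E^+[Y^+,C]$. For every column set $J\supseteq Z$,
$$\operatorname{rank}E^+[Y^+,J]=|Z|+\operatorname{rank}E[Y,J\setminus Z].$$
Comparing $J=T(Y^+)\cup Z$ with $J=C$ proves the claim. ∎

An arbitrary graph need not have a suitable elimination. The next proposition shows that failure is equally useful.

**Proposition 7.** For each $c$ there are a constant $K=K(w,c)$ and a polynomial-time algorithm that, given a graph $G$ with at least one vertex, returns one of the following:

- **(a)** a list of between 1 and $|V|$ nonempty vertex sets, each of size at most $K$, such that every modulator meets at least half of them;
- **(b)** sets $T(v)\subseteq V$ of size at most $K$ such that $\rho_G(X)=\operatorname{rank}M[X,T(X)\setminus X]$ whenever $|X|\le c$.

*Proof.* Put $d=64\cdot16^w+1$. A *core* is a pair $(A,B)$ of possibly overlapping vertex sets such that:

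- $|A|\ge2$;
- the rows of $M[B,A]$ are distinct;
- any two columns of $M[B,A]$ differ in more than $d$ positions.

On any submatrix $M[R,C]$, we can try to build a $d$-elimination greedily. At each step we look for a valid pair $x_i,x_{p(i)}$ among the remaining columns. Suppose we get stuck with remaining set $A$. Choosing one row for each restriction to $A$ then gives a core $(A,B)$ with $A\subseteq C$ and $B\subseteq R$.

Run this procedure on $M$. If it succeeds, apply Lemma 6 with parameter $2c$ and $Y=Z=X$. The sets $T(v)\cup T^\circ(v)$ give (b).

Otherwise we have a core $(A,B)$. Pick $a_0\in A$ and $b_0\in B$, and run the procedure on both $M[B,A\setminus\{a_0\}]$ and $M[A,B\setminus\{b_0\}]$. A failure gives a core with smaller $|A|+|B|$, and we repeat with that core. Eventually both runs succeed. We now construct two families of sets of bounded size.

*Separating $B$.* Apply Lemma 6 with parameter 2 to $M[B,A\setminus\{a_0\}]$, and add $a_0$ to each set. We obtain sets $T_1(b)\subseteq A$ such that distinct $b,b'\in B$ differ on some vertex of $T_1(b)\cup T_1(b')$.

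*Separating $A$ many times.* Apply Lemma 6 with parameter $d+1$ to $M[A,B\setminus\{b_0\}]$. Any two rows of this matrix differ in at least $d$ columns. Define
$$T^{(1)}(a)=T(a),\qquad T^{(i+1)}(a)=T^{(i)}(a)\cup T^\circ\bigl(T^{(i)}(a)\bigr).$$
For $i\le d$, distinct $a,a'\in A$ differ on at least $i$ vertices of $T^{(i)}(a)\cup T^{(i)}(a')$. This follows by induction: given a set $Z$ of $i<d$ such vertices, Lemma 6 with $Y=\{a,a'\}$ supplies another one in $T(Y)\cup T^\circ(Z)$. Put $T_2=T^{(d)}$.

We output the sets
$$\Gamma(a)=\{a\}\cup T_2(a)\cup T_1(T_2(a)),\qquad a\in A.$$

Let $S$ be a modulator. Put $A_0=\{a\in A:\Gamma(a)\cap S=\emptyset\}$ and $B_0=T_2(A_0)$. Both sets avoid $S$. We must show that $|A_0|\le|A|/2$, so we may assume $|A_0|\ge2$. Then $|B_0|\ge d$.

Since $T_1(B_0)\subseteq A\setminus S$, the vertices of $B_0$ have distinct traces on $A\setminus S$. Corollary 4, applied in $G-S$, gives $|B_0|\le\lambda|A|$.

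Apply Lemma 3 to $G-S$ with singleton atoms, $B_0$ marked, and $t=d-1$. Two vertices of $A_0$ differ on at least $d$ vertices of $B_0$. If they lie in the same piece, they therefore have different traces outside it. So each piece contains at most $4^w$ vertices of $A_0$, and
$$|A_0|\le4^w\cdot\frac{4\lambda|A|}{d-1}=\frac{|A|}2.\qquad∎$$

## 5. The sampling theorem

**Theorem 8.** There are $\varepsilon=\varepsilon(w)>0$ and a polynomial-time algorithm with the following behaviour. Given a graph $G$ with at least one vertex, it computes a partition $\mathcal P$ of $V$ into protrusions and a distribution $\mu$ on $\mathcal P$. Every nonempty modulator $S$ satisfies
$$\mu\{P\in\mathcal P:P\cap S\ne\emptyset\}\ge\varepsilon.$$
The distribution is uniform on a list of $O(|V|)$ parts, with repetitions allowed.

*Proof.* Put $q=9^w$ and $t=8q$.

**The partition.** Start with the partition into singletons. Suppose some collection of more than $q$ and at most $t$ parts has a union that is a protrusion. Replace these parts by at most $q$ titanic parts, using Lemma 2. Repeat while possible.

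Each step takes polynomial time and decreases the number of parts. All parts remain titanic protrusions. Let $\mathcal P$ be the final partition, and let $m=|\mathcal P|$. If $m\le2q$, the uniform distribution works, so assume $m>2q$.

**Representatives.** For each part $P$, choose a nonempty set $R_P\subseteq P$ of at most $2w$ vertices whose rows span $M[P,V\setminus P]$. Let $V'=\bigcup_PR_P$ and $G'=G[V']$.

If $X$ is a union of parts, discarding first the redundant rows and then the redundant columns gives
$$\rho_G(X)=\rho_{G'}(X\cap V').\tag{4}$$

Apply Proposition 7 to $G'$ with $c=2wt$.

**Outcome (a).** For each returned set, list the at most $K$ parts that meet it, and concatenate these lists. Since $S\cap V'$ is a modulator of $G'$, the set $S$ meets at least a $1/(2K)$ fraction of the entries.

**Outcome (b).** For each part $P$, list $P$ and all parts meeting $T(R_P)$. The concatenated list has length at most $(1+2wK)m$.

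Call $P$ *damaged* if $S$ meets $P\cup T(R_P)$, and let $\delta$ be the number of damaged parts. Then $S$ meets at least $\delta$ entries. It suffices to prove that $\delta\ge m/(4wt+2)$.

Let $H$ be induced by the undamaged parts together with $V'\setminus S$. It avoids $S$, so $\operatorname{rw}(H)\le w$. At most $2w\delta$ of its vertices lie in damaged parts. Call these vertices *stray*.

Let $X$ be a union of at most $t$ undamaged parts. By (4) and (b), the columns $T(X\cap V')\setminus X$ span $M[X,V\setminus X]$. All these columns belong to $H$. Hence
$$\rho_H(Z)=\rho_G(Z)\qquad\text{for every }Z\subseteq X.\tag{5}$$
In particular, each undamaged part is titanic in $H$ and has cut-rank at most $2w$ there.

Apply Lemma 3 to $H$. The marked atoms are the undamaged parts, and the unmarked atoms are the stray singletons. There are at most $4m/t=m/(2q)$ pieces.

A piece with no stray vertex is a protrusion of $G$, by (5). As no replacement step applies, it contains at most $q$ parts. There are at most $2w\delta$ other pieces, each containing at most $t$ undamaged parts. Therefore
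$$m-\delta\le\frac m2+2wt\delta,$$
which is the required inequality. ∎

## 6. Approximation and exact algorithms

Let $G\notin\mathcal H$, and compute $\mathcal P$ and $\mu$ by Theorem 8. Label the vertices of each part $P$ by their traces outside $P$. For $Y\subseteq P$, let $\tau_P(Y)$ be the type of $G[P\setminus Y]$. It takes at most $N:=N_{4^w}$ values. Fact (T2) gives the following.

**Exchange property.** If $S$ is a solution and $\tau_P(Y)=\tau_P(S\cap P)$, then $(S\setminus P)\cup Y$ is a solution.

Since the parts are disjoint, we can make exchanges in several parts successively.

### Proof of Theorem 1(1)

Let $\omega$ be the weight function. For each part $P$ and each type $\tau$ attained by a nonempty subset, use (T3) to compute a minimum-weight nonempty set $Y(P,\tau)\subseteq P$ with $\tau_P(Y(P,\tau))=\tau$. Choose one vertex $y(P,\tau)$ in it.

For each pair $(P,\tau)$, place mass $\mu(P)$ on $y(P,\tau)$. The total mass is at most $N$. Normalize it to a probability distribution $z$ on $V$.

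By the exchange property, some optimal solution $S^*$ meets each part $P$ in either the empty set or a set $Y(P,\tau)$. Theorem 8 then gives
$$z(S^*)\ge\alpha:=\varepsilon/N.$$

We now take a local-ratio step [BE]. Put
$$\theta=\min_{v:\,z(v)>0}\omega(v)/z(v).$$
Replace $\omega$ by $\omega-\theta z$, and delete a vertex whose weight is now zero. Repeat, recomputing $z$ each time, until the remaining graph is in 𝓗. Output the deleted vertices.

Each change of weights lowers the optimum by at least $\alpha\theta$, as witnessed by $S^*$. Deleting a vertex cannot raise the optimum, because 𝓗 is hereditary. Summing over all rounds gives $\alpha\sum\theta\le\mathrm{OPT}$.

Every output vertex has lost all of its original weight, and the total weight subtracted is $\sum\theta$. So the output has weight at most $\mathrm{OPT}/\alpha$.

There are at most $n$ rounds. In each, $z$ is proportional to an integer vector with entries $O(n)$, so the common denominator of the weights grows by a factor $O(n)$. The algorithm therefore runs in polynomial time.

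To make the ratio depend only on $w$, first run this algorithm for the class of all graphs of rank-width at most $w$. Then solve 𝓗-Deletion exactly on the remaining graph, using (T3). The second step costs at most $\mathrm{OPT}$. ∎

### Proof of Theorem 1(2)

This adapts the branching on degree buckets in [FLMS]. If $G\in\mathcal H$, return $\emptyset$. Otherwise, order the parts as $P_1,P_2,\dots$ by nonincreasing $\mu$.

The distribution $\mu$ is a convex combination of uniform distributions on prefixes of this order. Hence every solution meets at least an $\varepsilon$ fraction of some prefix. So, for some $j\ge1$, it meets at least $j$ parts of index at most $j/\varepsilon$.

Branch over all choices of

- integers $1\le j\le s\le k$;
- $j$ parts of index at most $j/\varepsilon$;
- positive sizes for these parts, with sum $s$;
- a type for each of these parts.

In each chosen part, use (T3) to find a minimum-weight deletion set of the chosen size that leaves the chosen type. Discard the branch if one does not exist. Otherwise delete these sets and recurse with budget $k-s$. Return the lightest solution found.

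Exchanges with these sets preserve cardinality and do not increase weight. So some branch deletes a subset of a minimum-weight solution of size at most $k$, and correctness follows by induction.

For a given $s$, the number of branches is at most
$$\sum_{j=1}^s\binom{s-1}{j-1}\left(\frac{eN}{\varepsilon}\right)^j\le\beta^s,\qquad\beta:=\frac{2eN}{\varepsilon}.$$
The number $R(k)$ of recursive calls satisfies $R(k)\le1+\sum_{s=1}^k\beta^sR(k-s)$. By induction, $R(k)\le(2\beta)^k$. ∎

## 7. The polynomial kernel

The proof of Theorem 1(3) has three stages. We partition the graph into blocks that have small cut-rank once any small solution is deleted. We then retain polynomially many blocks, and finally encode each retained block by a small table.

Computing extra solutions that avoid small sets is in the spirit of the redundant solutions of [AMSZ]. Selecting blocks through low-degree polynomials is in the spirit of [JP].

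Put $r=2w+1$ and $L=2\cdot4^w\cdot2^r$. Choose a constant $s$ so large that, with $\Delta=2rs$,
$$2^s>1+N_L\,(2\cdot4^w\cdot s\lambda\Delta)^L.\tag{6}$$
This is possible because the right side is polynomial in $s$.

Let the integer $\gamma$ bound our approximation ratio, and assume $1\le k\le n$. Compute an approximate solution $X$, and reject if $|X|>\gamma k$. Put $H=G-X$.

### 7.1 Blocks

For each $Z\subseteq X$ with $|Z|\le\Delta$, run the approximation on $G$ with weight $\gamma k+1$ on each vertex of $Z$ and weight 1 elsewhere. Call $Z$ *feasible* if the output $X_Z$ has weight at most $\gamma k$. In that case $X_Z\cap Z=\emptyset$ and $|X_Z|\le\gamma k$. The empty set is feasible, with $X_\emptyset=X$.

Call $X'\subseteq X$ *admissible* if all its subsets of size at most $\Delta$ are feasible. For every solution $S$ of size at most $k$, the set $X\setminus S$ is admissible.

For feasible $Z$, the graph $G_Z=G[(V(H)\setminus X_Z)\cup Z]$ has rank-width at most $w$. Apply Lemma 3 to it with singleton atoms, $Z$ marked, and $t=1$. Remove $Z$ from the pieces, and add each vertex of $X_Z\setminus X$ as a singleton.

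This gives a partition $\mathcal Q_Z$ of $V(H)$ into $O(k)$ sets. Each $Q\in\mathcal Q_Z$ satisfies
$$\rho_H(Q)\le2w+\gamma k,\qquad\operatorname{rank}M[Q,Z]\le r.\tag{7}$$
The classes of the common refinement of all the $\mathcal Q_Z$ are called *cells*.

For every two sets $Q,Q'$ from these partitions, possibly equal, choose a column basis of $M[Q\cup Q',V(H)\setminus(Q\cup Q')]$. Let $W$ be the union of these bases. By (7), $|W|=k^{O(1)}$.

Apply Lemma 3 to $H$ with singleton atoms, $W$ marked, and $t=1$. Call the resulting $k^{O(1)}$ pieces *regions*. The *colour* of a vertex in a region $R$ consists of $R$ together with the vertex's trace on $(V(H)\setminus R)\cup W$. Each region has at most $2\cdot4^w$ colours.

A *block* is a nonempty intersection of a cell and a region. Every vertex in some $X_Z\setminus X$, with $Z$ feasible, is a singleton block. Call these $k^{O(1)}$ blocks *special*, and the others *ordinary*.

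**Lemma 9.**

1. If $u,u'$ have the same colour and $v\in V(H)$ lies in neither of their blocks, then $M[u,v]=M[u',v]$.
2. For every block $C$ and every admissible $X'$, we have $\operatorname{rank}M[C,X']\le r$.
3. For feasible $Z$, the vertices of all ordinary blocks together have at most $\lambda\Delta$ traces on $Z$.

*Proof.* (1) If $v$ lies outside the region of $u$ and $u'$, this follows from the definition of colour. Otherwise $v$ lies in neither of their cells. So there are partition classes $Q\ni u$ and $Q'\ni u'$ that both avoid $v$. On the rows $Q\cup Q'$, column $v$ is a combination of columns in $W$. The vertices $u$ and $u'$ agree on those columns.

(2) Otherwise $\operatorname{rank}M[C,Z]=r+1$ for some $Z\subseteq X'$ of size $r+1\le\Delta$. This $Z$ is feasible, and $C$ lies in one class of $\mathcal Q_Z$. That contradicts (7).

(3) These vertices all belong to $G_Z$. Apply Corollary 4, the case $Z=\emptyset$ being trivial. ∎

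### 7.2 Retaining few blocks

For $Z\subseteq X$, the *$Z$-label* of a vertex of $H$ is its colour together with its trace on $Z$. The *$Z$-type* of a subset of a block is the type of its induced subgraph with these labels.

A *feature* is a pair $(Z,\tau)$, where $Z\subseteq X$, $|Z|\le2r$, and $\tau$ is the $Z$-type of some ordinary block. Its value on a block is 1 if the block has $Z$-type $\tau$, and 0 otherwise.

For a given $Z$ and a given region, the numbers of labels and types are bounded. Thus there are $k^{O(1)}$ features, and their values are computable by (T3).

For an ordinary block $C$, let $\Phi(C)$ be the vector of all products of fewer than $s$ of its feature values, including the empty product. Its dimension is $k^{O(1)}$.

Retain all special blocks. Then perform $k+N_L+2$ rounds. In each round, among the ordinary blocks not yet retained, retain a subfamily whose $\Phi$-vectors form a basis of their span. In total, $k^{O(1)}$ blocks are retained.

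**Lemma 10.** Let $X'$ be admissible, and let $C$ be a block that is never retained. Every round retains a block with the same $X'$-type as $C$.

*Proof.* Consider only the features $(Z,\tau)$ with $Z\subseteq X'$. Let $\mathcal F$ be the set of vectors of their values on ordinary blocks.

First, blocks $C_1,C_2$ with the same vector have the same $X'$-type. By Lemma 9(2), the matrix $M[C_1\cup C_2,X']$ has a column basis $Z$ of size at most $2r$. On both blocks, the $X'$-label is the same function of the $Z$-label. Their $Z$-types agree, so (T1) applies.

Second, no $s$ features take all $2^s$ value patterns on $\mathcal F$. Let $Z^*$ be the union of the sets $Z$ of these features. It is feasible, since $|Z^*|\le\Delta$. Each feature is nonzero in only one region, because colours record regions.

By Lemma 9(3), the ordinary blocks in these at most $s$ regions use at most $2\cdot4^ws\lambda\Delta$ different $Z^*$-labels. By Lemma 9(2), each block uses at most $L$ of them. So these blocks have at most $N_L(2\cdot4^ws\lambda\Delta)^L$ different $Z^*$-types. The $Z^*$-type determines the $s$ feature values, and all other blocks give the zero pattern. The claim now follows from (6).

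It follows that every function $\mathcal F\to\mathbb F_2$ is a polynomial of degree less than $s$; this argument is standard [S]. Indeed, any $s$ coordinates miss some pattern. The indicator polynomial of that pattern vanishes on $\mathcal F$, and so expresses the product of those coordinates through terms of lower degree. Repeated substitution removes all monomials of degree at least $s$.

Apply this to the indicator of the vector of $C$. We obtain a linear functional of $\Phi$ that is 1 on $C$ and 0 on every ordinary block of a different $X'$-type. In each round, $\Phi(C)$ lies in the span of the chosen basis. So the functional cannot vanish on that whole basis. ∎

Let $G_0$ be induced by $X$ and the retained blocks.

**Lemma 11.** $G$ has a solution of size at most $k$ if and only if $G_0$ has a solution $S$ of size at most $k$ with $X\setminus S$ admissible.

*Proof.* For the forward direction, restrict the solution to $G_0$ and use heredity.

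Conversely, let $S$ be such a solution of $G_0$, and put $X'=X\setminus S$. Starting from $G_0-S$, we restore the omitted blocks one at a time and show that the graph stays in 𝓗.

Let $C$ be the next block. By Lemma 10, there are $j=N_L+2$ retained blocks $C_1,\dots,C_j$ that avoid $S$ and have the same $X'$-type as $C$. Give $C,C_1,\dots,C_j$ their $X'$-labels. The same labels occur in each block. By Lemma 9(1), equally labelled vertices of these blocks have the same neighbours in the rest of the current graph.

Adjacency between two different blocks among $C,C_1,\dots,C_j$ also depends only on labels. To see this, take a pair of vertices in different blocks. By Lemma 9(1), adjacency is preserved when we move either vertex to an equally labelled vertex in any of these blocks that does not contain the other. With at least three blocks, such moves connect all pairs with the given labels.

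Let $\tau_i$ be the type of $i$ copies of $C$ joined by this rule. By (T1), $\tau_{i+1}$ is a fixed function of $\tau_i$, and $G[C_1\cup\dots\cup C_j]$ has type $\tau_j$. The sequence takes at most $N_L$ values, so $\tau_j=\tau_{j+p}$ for some $p\ge1$.

By (T2), adding $p$ copies of $C$ keeps the graph in 𝓗. By heredity, so does adding $C$ alone. ∎

### 7.3 Encoding the blocks

Name the colours by integers. Record $k$, the graph $G[X]$, the feasible sets, and the following data for the retained blocks:

- the adjacency between colour classes of different blocks, which is well defined by Lemma 9(1);
- a row basis of $M[C,X]$ for each block $C$;
- for each block $C$, each $Z\subseteq X$ with $|Z|\le r$, and each type $\tau$ over the $Z$-labels of $C$, the *cost*
$$\min\{|Y|:Y\subseteq C,\ C\setminus Y\text{ has }Z\text{-type }\tau\},$$
recorded as $k+1$ if it exceeds $k$ or is undefined.

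These data take $k^{O(1)}$ bits. They are computable in polynomial time by (T3).

The condition in Lemma 11 is an NP question about these data. A verifier guesses an admissible $X'$. For each block $C$, it finds a column basis $Z_C$ of $M[C,X']$ from the stored row basis. By Lemma 9(2), $|Z_C|\le r$. It then guesses a $Z_C$-type $\tau_C$ for each block, and checks that $|X\setminus X'|$ plus the total cost is at most $k$.

Next it assembles a graph from $G[X']$ and a constant-size representative of each type $\tau_C$. Colours determine the edges between blocks. Traces on $Z_C$, together with the column dependencies of the stored row basis, determine the edges to $X'$. The verifier accepts if this graph is in 𝓗.

By repeated use of (T2), the assembled graph is in 𝓗 exactly when deleting $X\setminus X'$, together with subsets of the blocks that leave the guessed types, is a solution of $G_0$. So the verifier is correct.

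If 𝓗 is infinite, it is a nontrivial hereditary class, and 𝓗-Deletion is NP-hard [LeY]. Apply a polynomial-time many-one reduction from our NP question to 𝓗-Deletion. It produces an equivalent instance whose size and parameter are $k^{O(1)}$.

If 𝓗 is finite, the problem is solvable in polynomial time by enumerating the surviving vertices. This proves Theorem 1(3). ∎
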